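\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,fullpage}
\usepackage[T1]{fontenc}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem*{theo*}{Theorem}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[subsubsection]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\BK}{\mathfrak{S}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ov}[1]{\overline{#1}}

\title{Hodge numbers of smooth proper schemes over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} Fontaine and Abrashkin showed that the generic fibre of a smooth proper scheme over $\Z$ has no off-diagonal Hodge numbers in degree at most three. We extend this, unconditionally, to degrees four and five, and to degree six when $h^{6,0}\leq 1$. The proof classifies the $2$-adic Galois representations of level one and small weight, in any rank, using prismatic $F$-crystals.
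\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction} Let $Y$ be a smooth proper scheme over $\Z$ and write $h^{i,j}$ for the Hodge numbers of $Y_\Q$. The theorem that there is no non-zero abelian scheme over $\Z$ (see \cite{Fon85}) says that $h^{1,0}=0$. Fontaine \cite{Fon93} and Abrashkin \cite{Abr89} went on to prove that \[h^{i,j}=0\quad\text{for } i\neq j \text{ and } i+j\leq 3.\]

Much more is expected. Granting the automorphy of the cohomology of $Y$, the classification of Chenevier--Lannes \cite{CL} gives the same vanishing for $i+j\leq 10$. Abrashkin has treated degree four under the generalised Riemann hypothesis (see \cite{Abr14}). As far as I know, the published unconditional range has remained $i+j\leq 3$.

Our main result enlarges this range:

\begin{theo*} Let $Y$ be smooth and proper over $\Z$. Then $h^{i,j}=0$ for $i\neq j$ and $i+j\leq 5$. The same holds for $i+j=6$ provided that $h^{6,0}\leq 1$.
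\end{theo*}

In particular, no variety of dimension between one and six with trivial canonical bundle has a smooth proper model over $\Z$. A connected smooth proper $\Z$-scheme of relative dimension at most five has polynomial point count, has a point over every $\Z_p$ and has no non-trivial finite \'etale cover. We also find that there is no smooth cubic hypersurface over $\Z$ of dimension between $1$ and $17$.\footnote{Assuming the Hasse--Weil conjecture, Chenevier \cite{Che} excludes smooth hypersurfaces in a far larger range.}

Behind the theorem is a statement about Galois representations, with no restriction on their dimension:

\begin{theo*} Let $V$ be a $2$-adic representation of $\Gal(\ov{\Q}/\Q)$ which is unramified outside $2$ and crystalline at $2$. Assume that its Hodge--Tate weights lie in $[0,5]$, or that they lie in $[0,6]$ and each of $0$ and $6$ occurs at most once. Then $V$ is a successive extension of Tate twists $\Q_2(-w)$.
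\end{theo*}

The arguments of Fontaine and Abrashkin rest on Fontaine--Laffaille theory, so they need a prime which is large compared with the weights. The root discriminants that arise are then too large for the unconditional discriminant bounds. We work instead at the prime $2$, far outside the Fontaine--Laffaille range, and this calls for substitutes for both of the local steps in their method.

The article is organised as follows.

In Section \ref{sec:ram} we bound the ramification of crystalline representations modulo $2$. For weights in $[0,5]$ the resulting root discriminants are at most $2^{17/4}$. The bound comes from evaluating a prismatic $F$-crystal on the Witt vectors of a non-reduced ring, as in the prismatization of Drinfeld \cite{Dri} and Bhatt--Lurie \cite{BL}.

In Section \ref{sec:fields} we show that a Galois number field with so little ramification has degree a power of $2$. Hence $V$ has pro-$2$ image.

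In Section \ref{sec:lattices} we pass from the reduction of $V$ to $V$ itself. We attach a height to each stable lattice and study a chain of lattices of least total height. All that is needed is one computation with Wach modules of rank two.

The two theorems and their consequences are deduced in Section \ref{sec:schemes}.

\section{Preliminaries}

\subsection{Conventions}

\subsubsection{Galois groups} We denote by $\Pi$ the Galois group of the maximal extension of $\Q$ unramified outside $2$ and $\infty$, and by $G$ the absolute Galois group of $\Q_2$. We fix a decomposition map $G\to \Pi$. The ramification groups $G^u$ are numbered as in \cite{Ser}, so that $G^u$ is the inertia group for $-1<u\leq 0$.

A $2$-adic representation is a continuous representation on a finite dimensional $\Q_2$-vector space. Its weights are its Hodge--Tate weights, normalised so that $\Q_2(-1)$ has weight $1$. Lattices are always Galois stable. For a lattice $T$ we write $\ov{T}=T/2T$.

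\subsubsection{Period rings} Let $C$ be the completion of $\ov{\Q}_2$, let $\OO$ be its ring of integers and let $\OO^\flat\subset C^\flat$ be their tilts. The valuations are normalised by $v(2)=1$ and $v(a)=v(a^\sharp)$. The valuation of a vector is the least valuation of its entries. For a vector or matrix $x$ in characteristic $2$ we write $x^{(2)}$ for the result of squaring its entries. As usual $\Ainf=W(\OO^\flat)$ and $\theta:\Ainf\to\OO$ is Fontaine's map.

Let $A=\Z_2[[X]]$ with $\varphi(1+X)=(1+X)^2$, and put $\xi=X+2$. Then $(A,(\xi))$ is a prism, on which $\gamma\in\Gamma=\Z_2^\times$ acts by $1+X\mapsto(1+X)^\gamma$. Choose $\epsilon=(-1,\zeta_4,\zeta_8,\ldots)\in\OO^\flat$ and embed $A$ in $\Ainf$ by $1+X\mapsto[\epsilon]$. Then $\xi$ generates $\ker(\theta)$, and $G$ acts on $A$ through the cyclotomic character $G\to\Gamma$. Modulo $2$ we obtain $\F_2[[X]]\subset\OO^\flat$ with $v(X)=1$.

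\subsection{Reminders on prismatic $F$-crystals}

\subsubsection{The crystal of a lattice}\label{sss:crystal} A prismatic $F$-crystal $\E$ on $\Z_2$ assigns to each bounded prism $(B,J)$ a finite projective $B$-module $\E(B)$ and an isomorphism $\varphi^*\E(B)[1/J]\to\E(B)[1/J]$, compatibly with base change. By Theorem 5.6 of \cite{BS23}, the functor \[\E\mapsto T=(\E(\Ainf)\otimes_{\Ainf} W(C^\flat))^{\varphi=1}\] is an equivalence between prismatic $F$-crystals and lattices in crystalline representations of $G$. One has $T\otimes W(C^\flat)=\E(\Ainf)\otimes W(C^\flat)$.

Moreover, the elementary divisors of $\varphi$ on $\E(\Ainf)\otimes B_{\mathrm{dR}}^+$ are the $\xi^{w}$, where $w$ runs through the weights of $T$ with multiplicity (see \S 7 of \cite{BS23} and 1.2.2 of \cite{Kis}). If the weights are non-negative then $\varphi$ preserves the modules $\E(B)$.

\subsubsection{Wach modules}\label{sss:wach} Let $T$ be a crystalline lattice of rank $d$ with weights in $[0,r]$, and let $\E$ be its crystal. We put $N(T)=\E(A)$; compare \cite{Wac} and \cite{Ber}. This is a free $A$-module with commuting semilinear actions of $\varphi$ and $\Gamma$. As $A\to A/X=\Z_2$ is a $\Gamma$-invariant map of prisms, $\Gamma$ acts trivially on $N(T)/X$.

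Choose a basis $(n_i)$ of $N(T)$ and write $\varphi(n_i)=\sum_j\Phi_{ij}n_j$. The map $A_{(\xi)}\to B^+_{\mathrm{dR}}$ preserves uniformisers and $A=A[1/\xi]\cap A_{(\xi)}$. So (\ref{sss:crystal}) gives:
\begin{enumerate}[label=\textup{(\roman*)}]
\item The matrices $\Phi$ and $\xi^r\Phi^{-1}$ have entries in $A$.
\item The rank of $\xi^r\Phi^{-1}$ modulo $\xi$ is the multiplicity of the weight $r$. Its rank modulo $(2,X)$ is therefore at most this multiplicity.
\end{enumerate}

\subsubsection{Coordinates modulo $2$}\label{sss:coords} In the basis $(n_i)$, the elements of $\ov{T}$ are the row vectors $t\in (C^\flat)^d$ with \[t^{(2)}\Phi=t.\] A linear form $\lambda:\ov{T}\to\F_2$ extends $C^\flat$-linearly to $N(T)\otimes C^\flat$. The column vector $x_\lambda=(\lambda(n_i))_i$ satisfies \[x_\lambda^{(2)}=\Phi x_\lambda\quad\text{and}\quad\lambda(t)=t\,x_\lambda.\] Comparing valuations in these equations and using (i) gives $v(x_\lambda)\geq 0$ and $v(t)\geq -r$.

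\section{Ramification}\label{sec:ram} In this section we show that an element of $\ov{T}$ with a small pole is fixed by a correspondingly large ramification group. The bound is expressed through the continuous increasing function \[\beta(c)=\min_{n\in\Z_{\geq 0}}\left(n+\frac{c}{2^n}\right)\qquad (c\geq 0).\]

\subsection{Witt vectors of a disc}

\subsubsection{}\label{sss:disc} Let $R$ be the $X$-adic completion of $\OO^\flat[z^{1/2^\infty}]$. It is a perfect ring. The Gauss valuation on $R[1/X]$, again denoted by $v$, is multiplicative. Put $R^\sharp=W(R)/\xi$, which is a $2$-adically complete $\OO$-algebra. We write $\theta:W(R)\to R^\sharp$ for the projection and $a^\sharp=\theta([a])$.

Evaluation at $z=0$ and $z=1$ gives two maps $R\to\OO^\flat$. These, and the maps they induce on $W(R)$ and $R^\sharp$, are written $f\mapsto f(0)$ and $f\mapsto f(1)$.

\begin{lemm}\label{lemm:sharp} Let $0\neq b\in\OO^\flat$ and let $a\in 1+bR$. Then $a^\sharp-1$ is divisible in $R^\sharp$ by every element of $\OO$ of valuation at most $\beta(v(b))$.
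\end{lemm}
\begin{proof} The Witt vector $[a]-1$ maps to zero in $W(R/b)$, so its components are of the form $ba_n$ with $a_n\in R$. Therefore \[a^\sharp-1=\sum_{n\geq 0}2^n\,(b^{1/2^n})^\sharp\,(a_n^{1/2^n})^\sharp.\] The element $2^n(b^{1/2^n})^\sharp$ has valuation $n+v(b)/2^n$, which is at least $\beta(v(b))$ and tends to infinity.
\end{proof}

\begin{lemm}\label{lemm:roots} Let $y\in\OO$ with $0<v(y-1)<\infty$. There is an $\eta\in\OO^\flat$ with $\eta^\sharp=y$ and $\beta(v(\eta-1))\geq v(y-1)$.
\end{lemm}
\begin{proof} Put $y_0=y$, let $y_{n+1}$ be a square root of $y_n$ which is as close to $1$ as possible, and put $a_n=v(y_n-1)$. The two factors of $y_n-1=(y_{n+1}-1)(y_{n+1}+1)$ differ by $2$, so the smaller of their valuations is at most $1$. Hence $a_{n+1}\geq\max(a_n/2,a_n-1)$. Thus $\eta=(y_n)_n$ satisfies \[v(\eta-1)=\lim_m 2^ma_m\geq 2^na_n\geq 2^n(a_0-n)\] for all $n$, which is the claim.
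\end{proof}

\subsection{The bound}

\begin{theo}\label{theo:ram} Let $T$ be a crystalline lattice with non-negative weights. Let $s\geq 0$ and let $t\in\ov{T}$ satisfy $v(t)\geq -s$. Then $G^u$ fixes $t$ for every $u>0$ with $u+1>\beta(2s)$.
\end{theo}
\begin{proof} Let $L/\Q_2$ be the finite Galois extension cut out by $\ov{T}$. Let $k$ be its residue field, $I$ its inertia group, $\pi$ a uniformiser and $E\in W(k)[U]$ the minimal polynomial of $\pi$. Let $1\neq\sigma\in\Gal(L/\Q_2)^u$ and let $\lambda$ be a linear form on $\ov{T}$. It is enough to prove that $(\sigma\lambda)(t)=\lambda(t)$.

\emph{Step 1: descending $\lambda$.} Choose $\pi^\flat\in\OO^\flat$ with $(\pi^\flat)^\sharp=\pi$. Let $\BK=W(k)[[U]]$ be the Breuil--Kisin prism, with $\varphi(U)=U^2$ and ideal $(E)$. Let $\iota:\BK\to\Ainf$ be the $W(k)$-linear map of prisms with $\iota(U)=[\pi^\flat]$.

In a basis of $\E(\BK)$, the coordinates $x$ of $\lambda$ satisfy $x^{(2)}=\Psi x$, where $\Psi$ is a matrix over $k[[\pi^\flat]]$ with non-zero determinant. They are therefore integral, and separable over $k((\pi^\flat))$. They are fixed by the absolute Galois group of $L(\pi^{1/2^\infty})$, which is also that of $k((\pi^\flat))$ by \cite{Win}. So they lie in $k[[\pi^\flat]]$. In other words, $\lambda$ is the base change along $\iota$ of a $\varphi$-equivariant linear form \[\lambda_0:\E(\BK)/2\to\BK/2.\]

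As $u>0$, we may apply (\ref{lemm:roots}) to $y=\sigma(\pi)/\pi$ and obtain an element $\eta$. The polynomials $U^{2^n}-\pi$ are irreducible over $L$, so $\sigma$ lifts to some $g\in G$ with $g(\pi^\flat)=\eta\pi^\flat$. The map $g\circ\iota$ is again $W(k)$-linear. Since $G$ acts on $\E(\Ainf)$ by functoriality, the base change of $\lambda_0$ along $g\circ\iota$ is $\sigma\lambda$.

\emph{Step 2: a prism containing both points.} The ring $\Ainf[U]/E$ is finite free over $\Ainf$. By Proposition 3.13 of \cite{BS22}, the envelope \[D=\Ainf[U]\{E(U)/\xi\}^\wedge\] is thus a bounded prism over $\Ainf$. By construction, a map from $D$ to a derived $(2,\xi)$-complete $\delta$-$\Ainf$-algebra $B$ is the same as a pair $(U_B,y_B)\in B^2$ with $\delta(U_B)=0$ and $E(U_B)=\xi y_B$. The ring $B$ is allowed to have $\xi$-torsion.

There is a natural map of prisms $\BK\to D$, and so \[\E(\BK)\otimes_{\BK}D=\E(D)=N(T)\otimes_AD.\] Thus $\lambda_0$ gives a vector $x_D\in(D/2)^d$ with $x_D^{(2)}=\Phi x_D$. There are unique maps $p_0,p_1:D\to\Ainf$ over $\Ainf$ with $p_0(U)=[\pi^\flat]$ and $p_1(U)=[\eta\pi^\flat]$. They extend $\iota$ and $g\circ\iota$, so by Step 1 \[p_0(x_D)=x_\lambda\quad\text{and}\quad p_1(x_D)=x_{\sigma\lambda}.\]

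\emph{Step 3: joining the two points.} Put $a=\pi^\flat(1+z(\eta-1))\in R$, so that $a(0)=\pi^\flat$ and $a(1)=\eta\pi^\flat$. By (\ref{lemm:sharp}) and the choice of $\eta$, the element $a^\sharp-\pi$ is divisible by $\sigma(\pi)-\pi$. Hence $E(a^\sharp)=\prod_{\tau\in I}(a^\sharp-\tau(\pi))$ is divisible by an element of $\OO$ of valuation \[m=\sum_{\tau\in I}\min\big(v(\tau(\pi)-\pi),\,v(\sigma(\pi)-\pi)\big).\] Since $\sigma\in\Gal(L/\Q_2)^u$, the formula for the Herbrand function in Lemma 3 of \cite[IV]{Ser} gives $m\geq u+1$.

Choose a rational number $c>2s$ with $\beta(c)\leq u+1$, an element $\varpi\in\OO^\flat$ of valuation $c$, and an integer $n\geq 0$ with $\beta(c)=n+c/2^n$. Let $\omega\in\Ainf$ be the Witt vector whose $n$th component is $\varpi$ and whose other components vanish. Then $\theta(\omega)$ has valuation $\beta(c)\leq m$. So $E(a^\sharp)=\theta(\omega f)$ for some $f\in W(R)$.

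As $E(a^\sharp)$ vanishes at $z=0$ and $z=1$, both $f(0)$ and $f(1)$ lie in $\xi\Ainf$. After subtracting $(1-[z])f(0)+[z]f(1)$ from $f$, we may assume that $f(0)=f(1)=0$. Now write \[E([a])=\omega f+\xi y'\quad\text{with } y'\in W(R).\] Then $\xi y'(0)=E([\pi^\flat])$ and $\xi y'(1)=E([\eta\pi^\flat])$.

Let $S=R/\varpi$. The ideal $(2,\xi)$ is nilpotent in each ring of truncated Witt vectors of $S$, so the $\delta$-ring $W(S)$ is derived $(2,\xi)$-complete. The image of $\omega$ in $W(S)$ is zero. Hence the pair $([a],y')$ defines a map \[D\to W(S).\] Its specialisations at $z=0$ and $z=1$ are the compositions of $p_0$ and $p_1$ with $\Ainf\to W(\OO^\flat/\varpi)$, since they are given by the same pairs.

\emph{Step 4: conclusion.} Let $x\in R^d$ lift the image of $x_D$ under $D\to W(S)\to S$. Modulo $\varpi$ we have \[x^{(2)}\equiv\Phi x,\qquad x(0)\equiv x_\lambda,\qquad x(1)\equiv x_{\sigma\lambda}.\] The element $e=tx\in R[1/X]$ satisfies $e^2-e=t^{(2)}(x^{(2)}-\Phi x)$, so that $v(e^2-e)\geq c-2s>0$. The Gauss valuation is multiplicative, so there is an $e_0\in\F_2$ with $v(e-e_0)>0$. Evaluating at $z=0$ and $z=1$, and using $c>s$, we find that $\lambda(t)=e_0=(\sigma\lambda)(t)$.
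\end{proof}

\begin{rema} For weights in $[0,r]$ we may take $s=r$ for every $t$. When $r=1$ this is the bound of \cite{Fon85}. Bounds in the Fontaine--Laffaille range are due to Fontaine \cite{Fon93} and Abrashkin \cite{Abr90}. Bounds which grow logarithmically with $r$ were obtained by Caruso--Liu \cite{CaL} and, by prismatic methods, by \v{C}oupek \cite{Cou}. We have given a full proof because the exact constant matters below. Detecting ramification by joining conjugates of $\pi$ inside a disc is the point of view of Abbes--Saito \cite{AS}.
\end{rema}

\subsection{Small weights} The values of $\beta$ which we need are \[\beta(10)=1+\tfrac{13}{4},\qquad\beta(\tfrac{34}{3})=1+\tfrac{41}{12},\qquad\beta(12)=1+\tfrac72.\]

\begin{lemm}\label{lemm:top} Let $T$ be a crystalline lattice with weights in $[0,6]$, in which the weight $6$ occurs at most once. Then either $v(t)\geq-17/3$ for all $t\in\ov{T}$, or $v(t)\geq-5$ for all $t$ in a subspace of codimension at most one.
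\end{lemm}
\begin{proof} Work modulo $2$ and put $\Theta=X^6\Phi^{-1}$. For $t\in\ov{T}$, the vector $t'=X^6t$ is integral and satisfies $t'^{(2)}=t'\Theta$. By (\ref{sss:wach}), the reduction $\Theta_0$ of $\Theta$ modulo $X$ is a matrix over $\F_2$ of rank at most one. So either $\Theta_0^2=0$ or $\Theta_0$ is an idempotent of rank one.

If $\Theta_0^2=0$ then $\Theta\Theta^{(2)}$ is divisible by $X$. From $(t'^{(2)})^{(2)}=t'\Theta\Theta^{(2)}$ we get $v(t')\geq 1/3$.

Otherwise we may change basis so that $\Theta_0=\mathrm{diag}(1,0,\ldots,0)$. Then \[v(t_1'^2-t_1')\geq 1+v(t')\quad\text{and}\quad 2v(t_i')\geq 1+v(t')\text{ for }i>1.\] The residue class of $t_1'$ thus defines a linear form $\ov{T}\to\F_2$. If $t\neq 0$ lies in its kernel then $v(t_1')\geq 1+v(t')$. Hence $v(t')=v(t_i')$ for some $i>1$, and so $v(t')\geq 1$.
\end{proof}

\subsubsection{}\label{sss:small} We say that a crystalline representation has \emph{small weights} if its weights lie in $[0,5]$, or if they lie in $[0,6]$ and each of $0$ and $6$ occurs at most once.

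\begin{coro}\label{coro:ram} Let $T$ be a crystalline lattice with small weights. Then $G^u$ acts trivially on $\ov{T}$ for $u>7/2$, and at least one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G^u$ acts trivially for all $u>41/12$.
\item $G^u$ acts through a group of order at most $2$ for all $u>13/4$.
\end{enumerate}
\end{coro}
\begin{proof} The first claim is (\ref{theo:ram}) with $s=6$. If the weights lie in $[0,5]$, then (a) follows on taking $s=5$.

In the remaining case (\ref{lemm:top}) applies to both $T$ and $T^\vee(-6)$, whose reductions are dual to each other. If its first alternative holds for either of them, we get (a) by taking $s=17/3$. If not, take $s=5$. For $u>13/4$ the group $G^u$ then fixes pointwise a subspace of codimension at most one in $\ov{T}$, and likewise in the dual. So the endomorphisms $g-1$, for $g\in G^u$, all vanish on one hyperplane and all take values in one line. There is only one non-zero endomorphism with these properties, which gives (b).
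\end{proof}

\section{Fields ramified only at $2$}\label{sec:fields} We now compare (\ref{coro:ram}) with lower bounds for discriminants. The argument is of the kind introduced by Tate \cite{Tat}; see also \cite{Har}.

\subsection{Discriminants}

\subsubsection{} For a number field $K$ unramified outside $2$, write $|d_K|=2^{\rho(K)[K:\Q]}$. If $K$ is Galois over $\Q$ and $G_K^u$ denotes the image of $G^u$ in $\Gal(K/\Q)$, then \begin{equation}\rho(K)=\int_{-1}^\infty\Big(1-\frac{1}{|G_K^u|}\Big)\,du.\label{eq:disc}\end{equation}

Poitou \cite{Poi} proves, unconditionally, that every totally imaginary field $K$ of degree $n$ satisfies \[\frac1n\log|d_K|\geq\gamma_0+\log 4\pi-7n^{-2/3},\] where $\gamma_0$ is Euler's constant.\footnote{His constant is $6.8604\ldots$, which we have rounded up to $7$.} As $\gamma_0+\log4\pi>3.10823$, a totally imaginary $K$ unramified outside $2$ satisfies: \begin{equation}\rho(K)\leq\tfrac{17}{4}\Rightarrow n<288,\qquad\rho(K)\leq\tfrac{35}{8}\Rightarrow n<1152,\qquad\rho(K)\leq\tfrac{53}{12}\Rightarrow n<1920.\label{eq:poitou}\end{equation} (The inequality gives $n<284$, $n<890$ and $n<1830$ respectively.)

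\subsubsection{An auxiliary field} Let $F$ be obtained from $\Q(\zeta_8)$ by adjoining the square roots of all units of $\Z[\zeta_8,1/2]$. This unit group is isomorphic to $\Z/8\times\Z^2$. So $F$ is a Galois extension of $\Q$ of degree $32$, and it is unramified outside $2$.

\begin{lemm}\label{lemm:F} We have $\rho(F)\leq 4$, and $G_F^u=1$ for $u>13/4$.
\end{lemm}
\begin{proof} The field $\Q_2(\zeta_8)$ has ramification index $4$. Its quadratic characters thus have ramification break at most $8$ and conductor exponent at most $9$. The discriminant of $\Q(\zeta_8)$ is $2^8$, so the conductor--discriminant formula gives $32\rho(F)\leq 8\cdot 8+7\cdot 9<128$.

For $u>2$, the group $G^u$ is the ramification group of $\Q_2(\zeta_8)$ with upper index $3+4(u-2)$. This index exceeds $8$ when $u>13/4$.
\end{proof}

\subsection{The residual image}

\begin{prop}\label{prop:pro-2} Let $V$ be a $2$-adic representation of $\Pi$ which is crystalline at $2$ with small weights. Then $\Pi$ acts on $V$ through a pro-$2$ group.
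\end{prop}
\begin{proof} Choose a lattice $T\subset V$ and let $K$ be the compositum of $F$ and the field cut out by $\ov{T}$. It is enough to show that $\Gal(K/\Q)$ is a $2$-group.

By (\ref{coro:ram}) and (\ref{lemm:F}) we have $G^u_K=1$ for $u>7/2$. Moreover, (\ref{eq:disc}) gives $\rho(K)\leq 53/12$ in case (a), and $\rho(K)\leq 17/4+1/8<53/12$ in case (b). So $[K:F]<60$ by (\ref{eq:poitou}), and $\Gal(K/\Q)$ is solvable.

Let $K_0\supset F$ be the largest subfield of $K$ which is Galois over $\Q$ of degree a power of $2$, and put $P=\Gal(K_0/\Q)$. Assume that $K_0\neq K$. By solvability there is a field $K_0\subsetneq K_1\subset K$, Galois over $\Q$, such that $M=\Gal(K_1/K_0)$ is an elementary abelian $\ell$-group. The prime $\ell$ is odd by the maximality of $K_0$.

The prime $2$ is totally ramified in $K_0$. Indeed, a proper inertia subgroup of $P$ would lie in a normal subgroup of index two, and this would give an unramified quadratic extension of $\Q$. The residue field of $K_0$ at $2$ is therefore $\F_2$. An abelian extension of odd degree of a local field with this residue field is unramified. Hence $K_1/K_0$ is unramified and $\rho(K_1)=\rho(K_0)$.

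Suppose first that $M$ is not cyclic. Then $|M|\geq 9$, so that $m=[K_0:F]$ is $1$, $2$ or $4$. Every irreducible character $\chi$ of $P$ has conductor exponent at most $\frac92\chi(1)$. Separating the characters which factor through $\Gal(F/\Q)$ from the others in the conductor--discriminant formula, we get \[\rho(K_1)=\rho(K_0)\leq\frac{4}{m}+\Big(1-\frac1m\Big)\frac92.\] If $m\leq 2$ then $\rho(K_1)\leq 17/4$ and $[K_1:\Q]\geq 288$. If $m=4$ then $\rho(K_1)\leq 35/8$ and $[K_1:\Q]\geq 1152$. Both contradict (\ref{eq:poitou}).

Suppose now that $M$ is cyclic. We have $\Gal(K_1/\Q)=M\rtimes P$, where $P$ is identified with an inertia group. The kernel $P'$ of the action of $P$ on $M$ is normal in $M\rtimes P$, and $P/P'$ is abelian. So $K_1^{P'}$ is an unramified cyclic extension of degree $\ell$ of the abelian field $K_0^{P'}$. The conductor exponent of the latter is at most $9/2$, so it lies in $\Q(\zeta_{16})$. Thus $\ell$ divides the class number of $\Q(\zeta_{16})$, which is one. This is again a contradiction.
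\end{proof}

\section{Lattices}\label{sec:lattices} The purpose of this section is to classify the crystalline representations of $\Pi$ with pro-$2$ image and weights in $[0,6]$. Throughout, $V$ denotes such a representation and lattices are $\Pi$-stable.

The degree used below is the analogue for Wach modules of Fargues' degree of a finite flat group scheme \cite{Far}; see \cite{LWE} for Kisin modules. Varying a lattice in its isogeny class so as to optimise such a degree is an idea from the same circle.

\subsection{Degrees}

\subsubsection{}\label{sss:degree} For lattices $T'\subset T$ in $V$, put $N(T/T')=N(T)/N(T')$. By functoriality $N(T')[1/2]=N(T)[1/2]$. As $N(T')$ is free and $A[1/2]\cap W(C^\flat)=A$, the map \[N(T/T')\to N(T/T')\otimes_AW(C^\flat)=(T/T')\otimes W(C^\flat)\] is injective. In particular, $N(T/T')$ has no $X$-torsion.

The linear map $\varphi^*N(T/T')\to N(T/T')$ is bijective after inverting $X$. Its source has no $X$-torsion, because $\varphi:A\to A$ is flat and $X$ divides $\varphi(X)$. So it is injective with cokernel of finite length, and we denote this length by $\deg(T/T')$. The snake lemma gives \[\deg(T/T'')=\deg(T/T')+\deg(T'/T'')\] for $T''\subset T'\subset T$. By (\ref{sss:wach}) the cokernel is killed by $\xi^6$, and $\Gamma$ acts trivially on $N(T/T')/X$.

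\subsubsection{Planes}\label{sss:planes} Let $T''\subset T'\subset T$ be lattices, each of index two in the next, with $T/T''$ killed by $2$. Choose a basis $e_1,e_2$ of $T/T''$ with $e_1\in T'/T''$. Then \[g(e_1)=e_1\quad\text{and}\quad g(e_2)=e_2+\chi(g)e_1\] for a homomorphism $\chi:\Pi\to\F_2$. Every quadratic field unramified outside $2$ lies in $\Q(\zeta_8)$, so we may view $\chi$ as a homomorphism on $\Gamma$. We write $\chi_4$ for the homomorphism which cuts out $\Q(\zeta_4)$. Finally, put \[a=\deg(T'/T'')\quad\text{and}\quad b=\deg(T/T').\]

\begin{lemm}\label{lemm:plane} In the situation of \textup{(\ref{sss:planes})} we have the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $a>b$, there is a lattice $T^*$ strictly between $T''$ and $T$ with $\deg(T^*/T'')<a$.
\item If $a=b$, then $\chi=0$ or $\chi=\chi_4$.
\item If $a=b$ and $\chi=0$, then $\deg(T^*/T'')=\deg(T/T^*)=a$ for every lattice $T^*$ strictly between $T''$ and $T$.
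\end{enumerate}
\end{lemm}
\begin{proof} Write $N=N(T/T'')$, a free $\F_2[[X]]$-module of rank two. The kernel of $G\to\Gamma$ is the absolute Galois group of $\F_2((X))$ by \cite{Win}, and it acts trivially on $T/T''$. Hence \[N[1/X]=\F_2((X))e_1\oplus\F_2((X))e_2,\] with $\varphi(e_i)=e_i$.

Suppose that $T^*/T''$ is a stable line with generator $e$. Since $N(T/T^*)$ has no $X$-torsion, we have $N(T^*/T'')=N\cap\F_2((X))e$. If this module is generated by $X^me$, then $\varphi$ multiplies the generator by $X^m$, and so $\deg(T^*/T'')=m$. The same computation applies to the quotient $N(T/T')$. Thus $N$ has a basis \[n_1=X^ae_1,\qquad n_2=X^b(e_2+fe_1)\] with $f\in\F_2((X))$, and \[\varphi(n_1)=X^an_1,\qquad\varphi(n_2)=X^bn_2+X^{2b-a}(f^2-f)n_1.\] The matrix of $\varphi$ is integral, and so is $X^6$ times its inverse. This says that \begin{equation}v(f^2-f)\geq a-2b\quad\text{and}\quad v(f^2-f)\geq 2a-b-6.\label{eq:height}\end{equation} For $\gamma\in\Gamma$ we have \[\gamma(n_2)=(\gamma(X)/X)^b\big(n_2+X^{b-a}(\gamma(f)-f+\chi(\gamma))n_1\big).\] From now on assume that $a\geq b$. As $\Gamma$ acts trivially on $N/X$, we obtain \begin{equation}\gamma(f)-f+\chi(\gamma)\in X\F_2[[X]].\label{eq:gamma}\end{equation}

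Suppose that $v(f)<0$. Adding the inequalities (\ref{eq:height}) gives $4v(f)\geq 3(a-b)-6$. This forces $a=b$ and $v(f)=-1$. Now $\gamma(X)\equiv X+\binom{\gamma}{2}X^2$ modulo $X^3$, and $\binom{\gamma}{2}\equiv\chi_4(\gamma)$ modulo $2$. So $\gamma(f)-f\equiv\chi_4(\gamma)$ modulo $X$, and (\ref{eq:gamma}) gives $\chi=\chi_4$.

Suppose that $v(f)\geq 0$. Then (\ref{eq:gamma}) gives $\chi=0$, so every line is stable. If $a=b$ then $N=X^a\F_2[[X]]\otimes(T/T'')$, and every line has degree $a$. If $a>b$, we replace $e_2$ by $e_2+e_1$ if necessary to arrange that $v(f)\geq 1$. The line spanned by $e_2$ then has degree $\max(b,a-v(f))<a$.

All three claims follow from these two cases.
\end{proof}

\subsection{Chains of least height}

\begin{lemm}\label{lemm:chain} Assume that $V$ is irreducible of dimension $d\geq 2$. There is a chain of lattices $T_0\supset T_1\supset\cdots\supset T_d=2T_0$, each of index two in the previous one, for which the degrees $\deg(T_{i-1}/T_i)$ are all equal.
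\end{lemm}
\begin{proof} By additivity, $\mu=\deg(T/2T)/d$ does not depend on the lattice $T$. Also by additivity, there is a real valued function $h$ on the set of lattices with \[h(T)-h(T')=\deg(T/T')-\mu\cdot\mathrm{length}(T/T')\] whenever $T'\subset T$. We call $h$ the height. It satisfies $h(2T)=h(T)$. An irreducible representation has only finitely many lattices up to scaling, so $h$ takes finitely many values.

Consider the decreasing chains of lattices $(T_i)_{i\in\Z}$ with successive indices two and $T_{i+d}=2T_i$. They exist because $\Pi$ acts through a pro-$2$ group. Choose one for which $h(T_1)+\cdots+h(T_d)$ is least, and put $w_i=\deg(T_{i-1}/T_i)$.

As $d\geq 2$, each $T_{i-1}/T_{i+1}$ is killed by $2$. If $w_{i+1}>w_i$, then (i) of (\ref{lemm:plane}) gives a lattice $T^*$ strictly between $T_{i+1}$ and $T_{i-1}$ with $h(T^*)<h(T_i)$. Replacing each $T_{i+jd}$ by $2^jT^*$ would lower the total height. Therefore $w_{i+1}\leq w_i$ for all $i$. The sequence $(w_i)$ is periodic, so it is constant.
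\end{proof}

\begin{theo}\label{theo:lattices} Let $V$ be an irreducible $2$-adic representation of $\Pi$ with pro-$2$ image, which is crystalline at $2$ with weights in $[0,6]$. Then $V\cong\Q_2(-w)$ for some integer $w$.
\end{theo}
\begin{proof} Assume that $d=\dim V\geq 2$. Take a chain as in (\ref{lemm:chain}) and let $w$ be the common degree. Consider the lattice $T=\End(T_0)\cong T_0^{\oplus d}$ in $V^{\oplus d}$, on which $\Pi$ acts by left multiplication. For each $n$, the module $T/2^nT$ has a composition series all of whose steps have degree $w$.

We claim that every composition series of $T/2^nT$ has this property. As in the proof of the Jordan--H\"older theorem, any two composition series are linked by moves which change a single term. The subquotient of length two involved in such a move has two distinct stable subgroups of order two. It is therefore $\F_2^2$ with the trivial action, and the claim follows from (iii) of (\ref{lemm:plane}). By (ii) of (\ref{lemm:plane}), every subquotient of $T/2^nT$ as in (\ref{sss:planes}) thus has $\chi=0$ or $\chi=\chi_4$.

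Let $\Lambda\subset\End(T_0)$ be the $\Z_2$-algebra spanned by the image of $\Pi$. It is local with residue field $\F_2$; let $\mathfrak{m}$ be its maximal ideal. A non-zero linear form on $\mathfrak{m}/(\mathfrak{m}^2+2\Lambda)$ defines a surjective ring map $\Lambda\to\F_2[\varepsilon]/\varepsilon^2$. It sends $g\in\Pi$ to $1+\chi(g)\varepsilon$ for some $\chi\neq 0$. For $n$ large we have $\Lambda\cap 2^nT\subset 2\Lambda$, so this quotient of $\Lambda$ is a subquotient of $T/2^nT$. Hence $\chi=\chi_4$.

Let $\kappa\in\Lambda$ be the image of a complex conjugation. Since $\chi_4$ is non-zero on complex conjugation, no non-zero linear form on $\mathfrak{m}/(\mathfrak{m}^2+2\Lambda)$ vanishes on $\kappa-1$. So $\kappa-1$ spans this space. It follows that $\kappa$ generates the ring $\Lambda/2\Lambda$, and then $\Lambda=\Z_2[\kappa]$ by Nakayama's lemma. But $\kappa^2=1$, which contradicts the irreducibility of $V$.

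Thus $V$ is a character, of weight $w$ say. The crystalline character $V(w)$ has weight zero, so it is unramified at $2$. It is then unramified at every prime, and hence trivial by Minkowski's theorem.
\end{proof}

\section{Schemes over $\Z$}\label{sec:schemes} It remains to put the pieces together and to apply them to \'etale cohomology.

\subsection{Proofs of the main theorems}

\begin{theo}\label{theo:galois} Let $V$ be a $2$-adic representation of $\Pi$ which is crystalline at $2$ with small weights \textup{(\ref{sss:small})}. Then every irreducible subquotient of $V$ is of the form $\Q_2(-w)$.
\end{theo}
\begin{proof} By (\ref{prop:pro-2}) the image of $\Pi$ is pro-$2$. So (\ref{theo:lattices}) applies to each irreducible subquotient.
\end{proof}

\begin{theo}\label{theo:hodge} Let $Y$ be smooth and proper over $\Z$, and let $n\geq 0$. Among the pairs with $i+j=n$, assume that $h^{i,j}=0$ when $|i-j|>6$ and that $h^{i,j}\leq 1$ when $|i-j|=6$. Then $H^n(Y_{\ov{\Q}},\Q_2)$ is zero if $n$ is odd, and is a direct sum of copies of $\Q_2(-n/2)$ if $n$ is even. In particular, $h^{i,j}=0$ for $i+j=n$ and $i\neq j$.
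\end{theo}
\begin{proof} The representation $V=H^n(Y_{\ov{\Q}},\Q_2)$ is unramified outside $2$. It is crystalline at $2$, and the weight $i$ has multiplicity $h^{i,n-i}$ (see \cite{BMS}). By the assumption, a Tate twist of $V$ has small weights. So by (\ref{theo:galois}) each irreducible subquotient of $V$ is some $\Q_2(-w)$.

By \cite{Del}, the eigenvalues of geometric Frobenius at $3$ have absolute value $3^{n/2}$, so that $2w=n$. Hence $V=0$ if $n$ is odd. If $n$ is even, then $V(n/2)$ is crystalline with all weights zero. It is therefore unramified at every prime, and so trivial.
\end{proof}

The assumption of (\ref{theo:hodge}) is empty for $n\leq 5$. For $n=6$ it reads $h^{6,0}\leq 1$, by Hodge symmetry. This proves the first theorem of the introduction.

\subsection{Consequences}

\begin{coro} Let $Y$ be connected, smooth and proper over $\Z$ of relative dimension $d$.
\begin{enumerate}[label=\textup{(\roman*)}]
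\item If $1\leq d\leq 6$, then the canonical bundle of $Y_\Q$ is not trivial.
\item If $d\leq 5$, then $|Y(\F_q)|=\sum_ih^{i,i}q^i$ for every prime power $q$. In particular, $Y(\Z_p)$ is non-empty for every prime $p$.
\item If $d\leq 5$, then every connected finite \'etale cover of $Y$ has degree one.
\end{enumerate}
\end{coro}
\begin{proof} By Stein factorisation and Minkowski's theorem, the fibres of $Y$ are geometrically connected.

(i) A trivial canonical bundle would give $h^{d,0}=1$, contradicting (\ref{theo:hodge}).

(ii) By Poincar\'e duality the conclusion of (\ref{theo:hodge}) holds in every degree. For $q$ odd the count follows from the trace formula. For $q$ even it follows from the crystalline trace formula and the crystalline comparison theorem. The last claim is Hensel's lemma.

(iii) By (\ref{theo:hodge}) the structure sheaf of $Y_\Q$ has Euler characteristic one. The same is true for any connected finite \'etale cover of $Y$, as it is again smooth and proper over $\Z$. But passing to a cover multiplies this Euler characteristic by the degree.
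\end{proof}

\begin{coro} Let $n,e\geq 3$ and put $r=n-2\lceil n/e\rceil$. Assume that $r\leq 5$, or that $r=6$ and $e$ divides $n$. Then no hypersurface of degree $e$ in $\mathbf{P}^{n-1}_\Z$ is smooth over $\Z$. This applies to all $e\geq 3$ when $n\leq 7$, to quartics when $n\leq 13$ and to cubics when $n\leq 19$.
\end{coro}
\begin{proof} Let $Y$ be such a hypersurface. The primitive Hodge number of type $(i,n-2-i)$ is the number of ways of writing $(i+1)e$ as an ordered sum of $n$ integers in $[1,e-1]$ (see \S 2.1 of \cite{Che}). So the largest value of $|i-j|$ occurring in degree $n-2$ is $r$, and the corresponding primitive Hodge number is one when $e$ divides $n$. By (\ref{theo:hodge}) we must have $r=0$, which happens only for $(n,e)=(4,3)$. For a cubic surface the previous corollary gives $|Y(\F_2)|=1+14+4$, whereas $\mathbf{P}^3(\F_2)$ has $15$ points.
\end{proof}

\begin{rema} We have not reached the expected range $i+j\leq 10$, nor all of degree six. For arbitrary weights in $[0,6]$, Section \ref{sec:lattices} still applies and only (\ref{prop:pro-2}) is missing. In that case (\ref{theo:ram}) bounds the root discriminant by $2^{9/2}=22.62\ldots$, which is just above the limit $4\pi e^{\gamma_0}=22.38\ldots$ of Poitou's inequality.
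\end{rema}

\end{document}
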